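\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{MaxThm}[equation]{Theorem on the Maximal Function at the Endpoint}
\newtheorem{MainThm}[equation]{Theorem on Maximal Singular Integrals at the Endpoint}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\underline{v}}
\newcommand{\W}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}

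\begin{document}

\title[The two weight weak type $(1,1)$ inequality]{A characterization of the two weight weak type $(1,1)$ inequality for singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ and $v$ be weights on $\R$. We prove that the Hilbert transform $H$ maps $L^1(v)$ into $L^{1,\infty}(u)$ if and only if $Mu\le Cv$ and, for all intervals $Q$,
\[
\int_Q\ \sup_{r>0}\frac{|H_r(\chi_Qu)(x)|}{\essinf_{(x-r,x+r)}v}\,u(x)\,dx\le C\int_Qu(x)\,dx ,
\]
where $H_r$ is the truncation of $H$ at radius $r$. Muckenhoupt and Wheeden had conjectured that the first condition is enough, and Reguera and Thiele showed that it is not. Our characterization extends to all elliptic Calder\'on--Zygmund operators in $\R^n$, to the Cauchy transform and the Riesz transforms of every order, and to their maximal truncations with general measures. It also shows that the Muckenhoupt--Wheeden inequality becomes true for every weight $u$ once the maximal truncation of $T^*u$ is added to $Mu$.
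\end{abstract}

\maketitle

\section{Introduction}

By the work of Fefferman and Stein \cite{FS}, the maximal function maps $L^1(v)$ into $L^{1,\infty}(u)$ exactly when $Mu\le Cv$. This two weight $A_1$ condition is also necessary for the Hilbert transform \cite{MW}, and Muckenhoupt and Wheeden conjectured that it is sufficient. Reguera \cite{Re} disproved the dyadic form of the conjecture, and Reguera and Thiele \cite{RT} disproved the conjecture itself. Many sufficient conditions are known, and we review them below. To our knowledge no necessary and sufficient condition has been found, even for the Hilbert transform.

We give one in this paper. The starting point is the method by which Lacey, Sawyer and Uriarte-Tuero \cite{LSU} treated maximal singular integrals for $1<p<\infty$: a maximum principle localizes the operator to the Whitney cubes of its own level sets, and a testing condition controls what remains. Their weak type testing condition is
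\[
\int_QT_\flat(\chi_Qf\sigma)\,d\omega\le C\|f\|_{L^p(\sigma)}\,\omega(Q)^{1/p'}
\]
for all cubes $Q$ and all $f$. At $p=1$ it turns into a strong $L^1$ inequality, which fails for Lebesgue measure. So does the natural pointwise condition $|H(\chi_Qu)|\le Cv$. The endpoint needs a condition of another form.

We first describe the results for the Hilbert transform. Let
\[
H_rf(x)=\int_{|x-y|>r}\frac{f(y)}{x-y}\,dy,\qquad H_\natural f=\sup_{0<r<R<\infty}\Bigl|\int_{r<|x-y|<R}\frac{f(y)}{x-y}\,dy\Bigr| .
\]

\begin{itemize}
\item The inequality
\begin{equation}\label{Hweak}
u\bigl(\{|Hf|>\lambda\}\bigr)\le\frac C\lambda\int|f|\,v\,dx
\end{equation}
holds \emph{if and only if} $Mu\le Cv$ almost everywhere and
\begin{equation}\label{Htest}
\int_Q\ \sup_{r>0}\frac{|H_r(\chi_Qu)(x)|}{\essinf_{(x-r,x+r)}v}\,u(x)\,dx\le C\,u(Q)
\end{equation}
for all intervals $Q$. The same two conditions characterize \eqref{Hweak} with $H_\natural$ in place of $H$.

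\item For \emph{every} weight $u$,
\[
u\bigl(\{|Hf|>\lambda\}\bigr)\le\frac C\lambda\int|f|\,(Mu+H_\natural u)\,dx .
\]
\end{itemize}

Condition \eqref{Htest} involves one function for each interval. It contains no supremum over test functions, subsets or decompositions, and neither weight is assumed to be doubling.

We will need the result for the maximal function in a general form. Fix $0<\alpha\le n$. For a measure $\nu$ on $\R^n$, and with $B(x,s)$ the open ball, put
\[
M_r\nu(x)=\sup_{s\ge r}s^{-\alpha}|\nu|(B(x,s)),\qquad M\nu=\sup_{r>0}M_r\nu .
\]
Let $\sigma$ and $\omega$ be positive locally finite Borel measures, and let $v:\R^n\to[0,\infty]$ be Borel. In the classical case $\alpha=n$, $d\sigma=dx$ and $d\omega=u\,dx$. Write $\fA$ for the least constant in the $A_1$ condition
\begin{equation}\label{A1}
M\omega\le\fA\,v\qquad\sigma\text{-a.e.}
\end{equation}

\begin{MaxThm}[\cite{FS}]\label{t.FS}
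For all $f$ and $\lambda>0$,
\[
\omega\bigl(\{M(f\sigma)>\lambda\}\bigr)\le\frac{C\fA}{\lambda}\int|f|\,v\,d\sigma .
\]
\end{MaxThm}

\subsection{Endpoint Inequalities for Singular Integrals}

We consider complex kernels with
\begin{equation}\label{kernel}
\begin{split}
|K(x,y)|&\le C|x-y|^{-\alpha},\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|&\le C\frac{|x-x'|^\delta}{|x-y|^{\alpha+\delta}},
\end{split}
\end{equation}
the second line holding for $|x-x'|\le\frac12|x-y|$ and a fixed $0<\delta\le1$.

\begin{definition}
A kernel satisfying \eqref{kernel} is \emph{admissible} in either of two cases.
\begin{enumerate}
\item[(I)] $\alpha=n$, and $K$ is the kernel of a Calder\'on--Zygmund operator $T$. That is, $T$ is bounded on $L^2(\R^n)$, and $Tf(x)=\int K(x,y)f(y)\,dy$ for a.e.\ $x$ outside the support of a compactly supported $f$.
\item[(II)] $\alpha<n$ and $K(x,y)=-K(y,x)$. In this case $Tf(x)=\int K(x,y)f(y)\,dy$ converges absolutely for bounded $f$ of compact support.
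\end{enumerate}
\end{definition}

Fix a smooth nondecreasing function $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Set $K_r(x,y)=K(x,y)\zeta(|x-y|/r)$ and $K_\infty=0$. For a finite measure $\nu$ define
\begin{gather*}
T_r\nu(x)=\int K_r(x,y)\,d\nu(y),\qquad T_r^*\nu(y)=\int K_r(x,y)\,d\nu(x),\\
T_\flat\nu=\sup_{r>0}|T_r\nu| .
\end{gather*}
Let $\fN$ be the least constant in
\begin{equation}\label{weak}
\omega\bigl(\{T_\flat(f\sigma)>\lambda\}\bigr)\le\frac{\fN}{\lambda}\int|f|\,v\,d\sigma .
\end{equation}
Here and below, $f$ ranges over bounded Borel functions with compact support.

Our testing condition compares each truncation of the \emph{transposed} operator with the least value of $v$ at the same scale. Let $\vv(x,r)$ be the $\sigma$-essential infimum of $v$ on $B(x,r)$, which is $\infty$ if that ball is $\sigma$-null. Define
\[
\W\mu(x)=\sup_{r>0}\frac{|T_r^*\mu(x)|}{\vv(x,r)} ,
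\]
and let $\fT$ be the least constant in
\begin{equation}\label{test}
\int_Q\W(\chi_Q\omega)\,d\omega\le\fT\,\omega(Q),\qquad Q\text{ a cube}.
\end{equation}

\begin{MainThm}\label{t.main}
Let $K$ be admissible, and suppose that $\fA<\infty$. The following are equivalent.
\begin{enumerate}
\item The weak type inequality \eqref{weak} holds.
\item The testing condition \eqref{test} holds.
\item There are $0<\beta<1$ and $\tau<\infty$ such that for all dyadic cubes $Q$,
\begin{equation}\label{weaktest}
\omega\bigl(\{x\in Q:\W(\chi_Q\omega)(x)>\tau\}\bigr)\le\beta\,\omega(Q).
\end{equation}
\item There are $C,\tau<\infty$ such that for all bounded Borel sets $A$ and all $\lambda>0$,
\begin{equation}\label{exptest}
\omega\bigl(\{x\in A:\W(\chi_A\omega)(x)>\lambda\}\bigr)\le Ce^{-\lambda/\tau}\omega(A).
\end{equation}
\end{enumerate}
Moreover $\fA+\fN\approx\fA+\fT$, with constants independent of $\sigma$, $\omega$ and $v$.
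\end{MainThm}

The next theorem removes both the truncations and the hypothesis $\fA<\infty$. We say that we are in the \emph{Lebesgue setting} if $d\sigma=dx$ and, in case (I), $\omega$ is absolutely continuous. In that setting $\fN_0$ denotes the least constant in \eqref{weak} with $|Tf|$ in place of $T_\flat(f\sigma)$. A finite family of admissible kernels $K^1,\dots,K^J$ is \emph{elliptic} if $\sum_j|K^j(x,y)|\ge c|x-y|^{-\alpha}$.

\begin{theorem}\label{t.T}
\begin{enumerate}
\item In the Lebesgue setting, $\fA+\fN_0\approx\fA+\fN$ for every admissible kernel.
\item Suppose that $\{K^j\}$ is elliptic and that $\sigma$ and $\omega$ have no common point mass. Then $\fA\le C\sum_j\fN(K^j)$. In the Lebesgue setting also $\fA\le C\sum_j\fN_0(K^j)$.
\end{enumerate}
Thus, for an elliptic family, the weak type inequalities hold \emph{if and only if} \eqref{A1} holds and each kernel satisfies \eqref{test}.
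\end{theorem}

This covers the Hilbert transform, the Beurling and Cauchy transforms in the plane, and the vector Riesz transform with kernel $(x-y)/|x-y|^{\alpha+1}$ for every $0<\alpha\le n$. Sharp and smooth truncations at radius $r$ differ by at most $CM_r$. So by Theorem \ref{t.FS} and \eqref{growth} below, either kind may be used once \eqref{A1} holds. This gives the statement made about \eqref{Htest}.

There are two consequences for the Muckenhoupt--Wheeden inequality. For a locally finite measure $\omega$ put
\[
T^*_\natural\omega(y)=\sup_{0<r<R<\infty}\Bigl|\int(K_r-K_R)(x,y)\,d\omega(x)\Bigr| .
\]

\begin{corollary}\label{c.all}
For every admissible kernel, and all $\sigma$ and $\omega$,
\[
\omega\bigl(\{T_\flat(f\sigma)>\lambda\}\bigr)\le\frac C\lambda\int|f|\,\bigl(M\omega+T^*_\natural\omega\bigr)\,d\sigma .
\]
In the Lebesgue setting the same inequality holds for $T$.
\end{corollary}

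\begin{corollary}\label{c.MW}
A Calder\'on--Zygmund operator $T$ maps $L^1(Mu)$ into $L^{1,\infty}(u)$ if and only if, for all cubes $Q$,
\[
\int_Q\ \sup_{r>0}\frac{|T_r^*(\chi_Qu)(x)|}{M_ru(x)}\,u(x)\,dx\le C\,u(Q).
\]
\end{corollary}

We now compare these results with earlier work. P\'erez \cite{Pe} proved that Calder\'on--Zygmund operators map $L^1(M_{L(\log L)^\varepsilon}u)$ into $L^{1,\infty}(u)$; see \cite{HP} for maximal truncations. Domingo-Salazar, Lacey and Rey \cite{DLR} reduced the Orlicz bump to $L\log\log L\,(\log\log\log L)^{1+\varepsilon}$. Caldarelli, Lerner and Ombrosi \cite{CLO} showed that bumps which are $o(t\log\log t)$ do not suffice. Entropy conditions are studied by Rahm \cite{Ra}, and both kinds of condition in the recent paper of Rivera-R\'ios \cite{RR}. For a single $A_1$ weight the sharp constant is found in \cite{LOP,LNO}, and counterexamples in higher dimensions appear in \cite{CS}. When $v\equiv1$, case (II) of Theorem \ref{t.main} belongs to nonhomogeneous Calder\'on--Zygmund theory \cite{NTV1,To}, which we use in that case. For $p=2$ the two weight inequality for the Hilbert transform is characterized in \cite{LSSU,La,Hy}.

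\begin{remark}
The sufficient conditions just listed take no account of the kernel, and no condition of that kind can be necessary for each operator. Let $u(x_1,x_2)=w(x_1)$ on $\R^2$. For the Riesz transform $R_2$ we have $T^*_\natural u=0$ by symmetry. So by Corollary \ref{c.all}, $R_2$ maps $L^1(Mu)$ into $L^{1,\infty}(u)$ for every $w$. The same bound for $R_1$, applied to $g(x_1)\chi_{[-N,N]}(x_2)$ with $N\to\infty$, would give the Muckenhoupt--Wheeden inequality for $H$ and $w$, which can fail.
\end{remark}

\begin{remark}
Condition \eqref{Htest} implies $\int_Q|H(\chi_Qu)|\,uv^{-1}\,dx\le Cu(Q)$. The weights of \cite{RT} satisfy $|Hu|\gg Mu$ on a set carrying a fixed proportion of their mass, so they violate this when $v=Mu$. Corollary \ref{c.MW} says that a maximal form of this obstruction is the only one.
\end{remark}

\begin{problem}
Does Theorem \ref{t.main} hold for kernels with only a Dini modulus of continuity, as in \cite{LSU}? Our estimate of the linear term in \S\ref{s.linear} uses more than this.
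\end{problem}

\section{Overview of the Proofs, General Principles}

We write $X\lesssim Y$ for $X\le CY$, where $C$ depends only on $n$, $\zeta$, the constants of the kernel and, in case (I), the norm of $T$ on $L^2(\R^n)$. The total variation of $\nu$ is $\|\nu\|$, and $\ell(Q)$ is the side length of $Q$.

Three ideas come from \cite{LSU}. The first is the maximum principle on Whitney cubes with its good-$\lambda$ inequality, which has its origin in \cite{Sa}. We use it for both sufficiency and necessity. The second is to decompose at all heights simultaneously; here the heights are those of $v$ and not of $f$. The third is that the transpose of a linearized maximal truncation is H\"older continuous.

The sufficiency proof splits $T(f\sigma)$ into pieces $D_l$, where $D_l$ collects the scales at which $\vv\approx2^l$. Each piece satisfies the desired weak type bound. The difficulty is to add the pieces, since $L^{1,\infty}$ is not normable. We treat their partial sums as a semimartingale with respect to $\omega$. The quadratic variation is controlled one level at a time, in analogy with the theorem of Chanillo and Wheeden \cite{CW} for the square function. The drift is controlled by the testing function $\W$.

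\subsection{Preliminary Precaution}

The theorems are trivial if $\omega=0$ or if $v=\infty$ $\sigma$-a.e., and we exclude these cases. Replacing $v$ by $cv$ divides each of $\fA$, $\fN$, $\fN_0$, $\fT$ and $\W$ by $c$.

Considering the countably many balls with rational center and radius, we see that
\begin{equation}\label{env}
\sup_{r>0}\vv(y,r)\le v(y)\qquad\text{for $\sigma$-a.e.\ }y .
\end{equation}
If $y\in B(x,r)$ and $s\ge r$, then $B(x,s)\subset B(y,2s)$. So \eqref{A1} gives
\begin{equation}\label{growth}
M_r\omega(x)\le2^\alpha\fA\,\vv(x,r),\qquad x\in\R^n,\ r>0 .
\end{equation}
In particular, if $\fA<\infty$ then $\vv>0$, and $\omega(B(0,R))=O(R^\alpha)$ as $R\to\infty$. Theorem \ref{t.FS} follows from \eqref{growth} and the Vitali covering lemma. Since $\vv(\cdot,r)$ is upper semicontinuous, $\W\mu$ is lower semicontinuous.

\subsection{Linearizations}

Fix $\kappa\ge1$; constants in the next two displays may depend on it. If $|x-x'|\le\kappa r$, then \eqref{kernel} gives
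\begin{equation}\label{Kr}
|K_r(x,y)|\lesssim\frac1{(r+|x-y|)^{\alpha}},\qquad
|K_r(x,y)-K_r(x',y)|\lesssim\frac{|x-x'|^\delta}{(r+|x-y|)^{\alpha+\delta}} .
\end{equation}
If also $r/\kappa\le r'\le\kappa r$, then summing over dyadic annuli gives
\begin{equation}\label{move}
|T_r\nu(x)-T_{r'}\nu(x')|+M_{r'}\nu(x')\lesssim M_r\nu(x).
\end{equation}
The same estimates hold for the transposed kernel and for $T^*$.

Call $\rho:\R^n\to(0,\infty)$ a \emph{scale function} if $\inf\rho>0$ and $|\rho(x)-\rho(y)|\le\frac1{10}|x-y|$. Put
\[
T^\rho\nu(x)=\int K_{\rho(y)}(x,y)\,d\nu(y).
\]
This is the transpose of the linearization $\mu\mapsto T^*_{\rho(y)}\mu(y)$.

\begin{lemma}\label{l.lin}
Let $\rho$ be a scale function and $|x-x'|\le3\rho(x)$. Then
\begin{align}
|T^\rho\nu(x)-T_{\rho(x)}\nu(x)|&\lesssim M_{\rho(x)}\nu(x),\label{swap}\\
|T^\rho\nu(x)-T^\rho\nu(x')|&\lesssim\Bigl(\frac{|x-x'|}{\rho(x)}\Bigr)^\delta M_{\rho(x)}\nu(x).\label{holder}
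\end{align}
\end{lemma}

\begin{proof}
If $|x-y|\le8\rho(x)$, then $\frac15\rho(x)\le\rho(y)\le2\rho(x)$ and \eqref{Kr} applies. If $|x-y|>8\rho(x)$, then $\rho(y)\le\frac14|x-y|$ and $|x'-y|\ge\frac58|x-y|$. In this second case all the cutoffs involved equal $1$, and \eqref{kernel} applies. Hence
\begin{align*}
|K_{\rho(y)}(x,y)-K_{\rho(x)}(x,y)|&\lesssim\rho(x)^{-\alpha}\chi_{\{|x-y|\le8\rho(x)\}},\\
|K_{\rho(y)}(x,y)-K_{\rho(y)}(x',y)|&\lesssim|x-x'|^\delta(\rho(x)+|x-y|)^{-\alpha-\delta}.
\end{align*}
Integrate against $|\nu|$.
\end{proof}

\subsection{A Maximum Principle}

A bounded open set $\Omega$ is a disjoint union of dyadic \emph{Whitney cubes} $Q$ with
\begin{equation}\label{whitney}
\dist(Q,\Omega^c)\lesssim\ell(Q),\qquad\sum_Q\chi_{15Q}\lesssim\chi_\Omega .
\end{equation}
We need the maximum principle of \cite{LSU} in a form that allows each source point its own truncation. For any Borel function $\rho:\R^n\to[0,\infty)$ define
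\begin{align*}
T^\rho_\flat\nu(x)&=\sup_{r>0}\Bigl|\int K_{\max(r,\rho(y))}(x,y)\,d\nu(y)\Bigr|,\\
M^\rho\nu(x)&=\sup_{s>0}s^{-\alpha}|\nu|\bigl(\{y:\max(|x-y|,\rho(y))<s\}\bigr).
\end{align*}
For $\rho=0$ these are $T_\flat\nu$ and $M\nu$. If $\nu$ is finite with compact support and $\lambda>0$, then $\Omega=\{T^\rho_\flat\nu>\lambda\}$ is open and bounded.

\begin{lemma}[Maximum Principle]\label{l.max}
Let $Q$ be a Whitney cube of this set $\Omega$, and put $\widehat Q=\{y\in3Q:\rho(y)\le\ell(Q)\}$. Then for $x\in Q$,
\[
T^\rho_\flat\nu(x)\le T^\rho_\flat(\chi_{\widehat Q}\nu)(x)+\lambda+CM^\rho\nu(x).
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell(Q)$ and $\Delta(y)=\max(|x-y|,\rho(y))$. Fix $r>0$ and let $s(y)=\max(r,\ell,\rho(y))$. Then
\[
\bigl|\chi_{\widehat Q^c}(y)K_{\max(r,\rho(y))}(x,y)-K_{s(y)}(x,y)\bigr|\lesssim\ell^{-\alpha}\chi_{\{\Delta(y)<C\ell\}} .
\]
Indeed, on $\widehat Q$ we have $\Delta\lesssim\ell$. Off $\widehat Q$ we have $\Delta\ge\ell$, so both kernels are $O(\ell^{-\alpha})$, and they agree if $\Delta\ge2\ell$.

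Choose $z\notin\Omega$ with $|x-z|\lesssim\ell$. By \eqref{Kr},
\[
|K_{s(y)}(x,y)-K_{s(y)}(z,y)|\lesssim\ell^\delta(\ell+\Delta(y))^{-\alpha-\delta}.
\]
Both errors have $|\nu|$-integral at most $CM^\rho\nu(x)$, and $|\int K_{s(y)}(z,y)\,d\nu(y)|\le\lambda$. So $T^\rho_\flat(\chi_{\widehat Q^c}\nu)(x)\le\lambda+CM^\rho\nu(x)$, and the lemma follows by sublinearity.
\end{proof}

\subsection{Control of a Single Level}

For a scale function $\Phi$ define the lower semicontinuous function
\[
S_\Phi\nu(x)=\sup_{r\ge\Phi(x)}\bigl(|T_r\nu(x)|+M_r\nu(x)\bigr).
\]
Suppressing a kernel below a Lipschitz scale is a device of Nazarov, Treil and Volberg \cite{NTV2}. The next lemma is the only place in the proof of Theorem \ref{t.main} where admissibility is used.

\begin{lemma}\label{l.one}
Let $K$ be admissible, $\mu$ a finite positive measure, and $\Phi$ a scale function. Suppose that
\[
M_{\Phi(x)}\mu(x)+|T^*_{\Phi(x)}\mu(x)|\le a,\qquad x\in\R^n .
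\]
Then $\mu(\{S_\Phi\nu>t\})\lesssim a\|\nu\|/t$ for all finite measures $\nu$ and all $t>0$.
\end{lemma}

\begin{proof}[Proof in case \textup{(I)}]
If $S_\Phi\nu(x)>t$, choose $r\ge\Phi(x)$ with $|T_r\nu(x)|+M_r\nu(x)>t$. These radii are bounded. By \eqref{move}, $T_\flat\nu+M\nu>ct$ on all of $B(x,r)$. Also $\mu(B(x,5r))\le5^nar^n$. The Vitali lemma now gives
\[
\mu(\{S_\Phi\nu>t\})\lesssim a\,|\{T_\flat\nu+M\nu>ct\}|\lesssim a\|\nu\|/t .
\]
The last step is the classical unweighted weak type bound \cite[Chapter I]{St}, which extends from $L^1$ to finite measures by mollification.
\end{proof}

For case (II) we quote a special case of two results on upper doubling measures. The $L^2(\mu)$ bound is the $Tb$ theorem of Hyt\"onen and Martikainen \cite{HM} with $b_1=b_2=1$, where antisymmetry makes weak boundedness automatic. The passage from it to the weak type bound is due to Hyt\"onen, Liu, Yang and Yang \cite{HLYY}.

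\begin{theorem}[\cite{HM,HLYY}]\label{t.upper}
Let $\mu$ be a finite positive measure on $\R^n$ without atoms. Let $\Lambda(x,r)>0$ be nondecreasing in $r$, with
\[
\mu(B(x,r))\le\Lambda(x,r),\qquad\Lambda(x,2r)\le C_0\Lambda(x,r),
\]
and with $\Lambda(x,r)\le C_0\Lambda(y,r)$ for $|x-y|\le r$. Let $k$ be a bounded antisymmetric kernel with
\[
|k(x,y)|\le\frac{C_0}{\Lambda(x,|x-y|)},\qquad
|k(x,y)-k(x',y)|\le\frac{C_0\,|x-x'|^\delta}{|x-y|^\delta\Lambda(x,|x-y|)}
\]
for $|x-x'|\le\frac12|x-y|$. Suppose that $|\int k(x,y)\,d\mu(y)|\le C_0$ for all $x$. Then $k$ defines an operator of norm at most $C$ on $L^2(\mu)$, and for all finite measures $\nu$,
\[
\mu\Bigl(\Bigl\{x:\sup_{r>0}\Bigl|\int_{|x-y|>r}k(x,y)\,d\nu(y)\Bigr|>t\Bigr\}\Bigr)\le\frac Ct\|\nu\| .
\]
Here $C$ depends only on $n$, $\delta$ and $C_0$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{l.one} in case \textup{(II)}]
We may assume that $\mu$ has no atoms. Indeed, by \eqref{Kr}, mollifying $\mu$ at a scale below $\inf\Phi$ changes $a$ by a bounded factor. The conclusion passes to the limit because $\{S_\Phi\nu>t\}$ is open.

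Divide $\mu$ by $a$, so that $a=1$, and set
\[
\Lambda(x,r)=(r+\Phi(x))^\alpha,\qquad k(x,y)=K(x,y)\,\zeta\Bigl(\frac{2|x-y|}{\Phi(x)+\Phi(y)}\Bigr).
\]
The function $\Lambda$ has the required properties, and $k$ is antisymmetric. The cutoff vanishes for $|x-y|\le\frac12\Phi(x)$, equals $1$ for $|x-y|\ge3\Phi(x)$, and has gradient $O(|x-y|^{-1})$. The bounds on $k$ follow from this and \eqref{kernel}. Moreover,
\[
\Bigl|\int k(x,y)\,d\mu(y)\Bigr|\le|T_{\Phi(x)}\mu(x)|+CM_{\Phi(x)}\mu(x)\lesssim1,
\]
because $T_r\mu=-T_r^*\mu$. So Theorem \ref{t.upper} applies.

For $r\ge\Phi(x)$, the integral $\int_{|x-y|>3r}k(x,y)\,d\nu(y)$ differs from $T_r\nu(x)$ by $O(M_r\nu(x))$. Finally, $\mu(\{x:M_{\Phi(x)}\nu(x)>t\})\lesssim\|\nu\|/t$ by the Vitali lemma.
\end{proof}

\section{The proof of Theorem \ref{t.main}: Sufficiency}

Clearly (4) implies (2). By Chebyshev's inequality, (2) implies (3) with $\beta=\frac12$ and $\tau=2\fT$. In this section we prove that (3) implies (1), with
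\begin{equation}\label{suff}
\fN\le C_\beta(\fA+\tau).
\end{equation}

\subsection{The Quantitative Estimate}

The main step says that the weak type inequality holds on any set where the testing function is bounded.

\begin{proposition}\label{p.key}
Let $\mu$ be a finite positive measure with $M\mu\le v$ $\sigma$-a.e. Let $E$ be a Borel set such that
\begin{equation}\label{onE}
|T^*_r\mu(x)|\le\vv(x,r),\qquad x\in E,\ r>0 .
\end{equation}
Then
\[
\mu\bigl(\{x\in E:T_\flat(f\sigma)(x)>\lambda\}\bigr)\lesssim\frac1\lambda\int|f|\,v\,d\sigma .
\]
\end{proposition}

We make some reductions. Put $\nu=f\sigma$ and $\mathcal I=\int|f|v\,d\sigma$. We may assume $\nu\ne0$, $\mathcal I<\infty$ and $E\ne\emptyset$. The hypotheses survive the addition of a small positive constant to $v$, so we may assume $\inf v>0$. Replacing $f$ by $f\chi_{\{v\le2^L\}}$ and using Fatou's lemma, we may also assume $v\le2^L$ on $\{f\ne0\}$ for some integer $L$.

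By homogeneity in $f$, it is now enough to prove that for each $\varepsilon>0$,
\begin{equation}\label{goal}
\mu\Bigl(\Bigl\{x\in E:\sup_{r\ge\varepsilon}|T_r\nu(x)|>C_1\Bigr\}\Bigr)\lesssim\mathcal I ,
\end{equation}
where $C_1\lesssim1$ and no constant depends on $\varepsilon$, $L$ or $\inf v$.

\subsection{The Initial Construction}

The \emph{levels} of $v$ are the increasing closed sets
\[
F_l=\{x:\vv(x,r)\le2^l\text{ for all }r>0\},\qquad l\in\mathbb Z .
\]
If $B(x,r)$ meets $F_l$, then $\vv(x,r)\le2^l$. By \eqref{env}, $v>2^l$ at $\sigma$-a.e.\ point outside $F_l$. So $\nu$ is carried by $F_L$. Let $l_0<L$ be the largest integer with $F_{l_0}=\emptyset$. Unless stated otherwise, $l$ runs over $l_0<l\le L$.

Put $\nu_l=\chi_{F_{l-1}^c}\nu$. Summing a geometric series gives
\begin{equation}\label{geom}
\sum_l2^l\|\nu_l\|\le4\,\mathcal I .
\end{equation}
Every term in the proof will be dominated by this sum or by $\mathcal I$.

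Define the scale functions
\[
\Phi_l(x)=\max\bigl\{\varepsilon,\ \tfrac1{10}\dist(x,E),\ \tfrac1{10}\dist(x,F_l)\bigr\}.
\]
We claim that
\begin{equation}\label{levelbound}
M_r\mu(x)+|T^*_r\mu(x)|\lesssim2^l,\qquad x\in\R^n,\ r\ge\Phi_l(x).
\end{equation}
The ball $B(x,11r)$ meets $F_l$, so \eqref{growth} for $\mu$ gives $M_r\mu(x)\lesssim M_{11r}\mu(x)\lesssim2^l$. The same ball contains a point $z\in E$, and $B(z,22r)$ meets $F_l$. Hence $|T^*_{22r}\mu(z)|\le2^l$ by \eqref{onE}. Now \eqref{move} completes the proof of \eqref{levelbound}.

Write $S_l=S_{\Phi_l}\nu_l$. By Lemma \ref{l.one},
\begin{equation}\label{Sl}
\mu(\{S_l>t\})\lesssim2^l\|\nu_l\|/t,\qquad t>0 .
\end{equation}
The \emph{good set} is
\[
G=\{x\in E:M\nu(x)\le1\text{ and }S_l(x)\le1\text{ for all }l\}.
\]
Theorem \ref{t.FS}, \eqref{Sl} and \eqref{geom} show that
\begin{equation}\label{bad}
\mu(E\setminus G)\lesssim\mathcal I .
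\end{equation}
So we may assume $G\ne\emptyset$. We suppress the kernel once more, this time away from $G$. Set
\[
\rho_l=\max\bigl\{\Phi_l,\tfrac1{10}\dist(\cdot,G)\bigr\},\qquad U_l=T^{\rho_l}\nu,\qquad D_l=U_l-U_{l-1},
\]
with $\rho_{l_0}=\infty$ and $U_{l_0}=0$. The $\rho_l$ are scale functions, nonincreasing in $l$, and the $U_l$ are bounded. Since $\rho_l=\rho_{l-1}$ on $F_{l-1}$,
\begin{equation}\label{Dl}
D_l(x)=\int\bigl(K_{\rho_l(y)}-K_{\rho_{l-1}(y)}\bigr)(x,y)\,d\nu_l(y).
\end{equation}
Each ball $B(x,11\rho_l(x))$ meets $G$, so by \eqref{move},
\begin{equation}\label{Mnu}
M_{\rho_l(x)}\nu(x)\lesssim1,\qquad x\in\R^n .
\end{equation}

\subsection{Reduction to the partial sums}

We show that
\begin{equation}\label{reduce}
\sup_{r\ge\varepsilon}|T_r\nu(x)|\le\max_l|U_l(x)|+C,\qquad x\in G .
\end{equation}
Let $x\in G$ and $r\ge\varepsilon$. Note that $\rho_l(x)=\Phi_l(x)=\max\{\varepsilon,\frac1{10}\dist(x,F_l)\}$. If $r<\rho_L(x)$, then $\nu$ has no mass in $B(x,10\rho_L(x))$, and so $T_r\nu(x)=T_{\rho_L(x)}\nu(x)$.

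We may therefore assume $\rho_l(x)\le r<\rho_{l-1}(x)$ for some $l$. Then $B(x,10r)$ misses $F_{l-1}$, so $\nu=\nu_l$ on this ball. It follows that
\[
|T_r\nu(x)-T_{\rho_l(x)}\nu(x)|=|T_r\nu_l(x)-T_{\rho_l(x)}\nu_l(x)|\le2S_l(x)\le2 .
\]
Finally $|T_{\rho_l(x)}\nu(x)-U_l(x)|\lesssim1$ by \eqref{swap} and \eqref{Mnu}. This proves \eqref{reduce}.

\subsection{A pointwise inequality}

The next step is in the spirit of the pathwise proofs of Doob's inequality \cite{ABPST}. Let $h(s)=\min\{1,(2-s)_+\}$, and put
\[
U^*_l=\max_{l_0\le j\le l}|U_j|,\qquad h_l=h(U^*_l),\qquad\phi_l=h_{l-1}\overline{U_{l-1}} .
\]
The $h_l$ are nonincreasing in $l$, and $h_{l_0}=1$. If $h_l<h_{l-1}$ at a point, then $|U_l|=U_l^*>1$ there. Summation by parts gives
\[
\sum_lh_{l-1}\bigl(|U_l|^2-|U_{l-1}|^2\bigr)=h_L|U_L|^2+\sum_l(h_{l-1}-h_l)|U_l|^2\ge1-h_L .
\]
The left side is at most $\sum_l|D_l|^2+2\operatorname{Re}\sum_l\phi_lD_l$. The right side is nonnegative, and equals $1$ where $U^*_L\ge2$. Integrating, we obtain
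\begin{equation}\label{split}
\mu(\{U^*_L\ge2\})\le\sum_l\int|D_l|^2\,d\mu+2\sum_l\Bigl|\int\phi_lD_l\,d\mu\Bigr| .
\end{equation}

\subsection{The Analysis of the Quadratic Term}

We claim that
\begin{equation}\label{quad}
\int|D_l|^2\,d\mu\lesssim2^l\|\nu_l\| .
\end{equation}

\begin{proof}
By \eqref{Dl} and \eqref{swap}, $|D_l(x)|$ is at most a constant times the sum of
\[
|T_r\nu_l(x)|+M_r\nu_l(x)
\]
over $r=\rho_l(x)$ and $r=\rho_{l-1}(x)$, an infinite radius being omitted. Both radii are at least $\Phi_l(x)$, so $|D_l(x)|\lesssim S_l(x)$.

Next choose $z\in G$ with $|x-z|<11\rho_l(x)$. For either radius $r$ we have $\Phi_l(z)\le\Phi_l(x)+\frac{11}{10}\rho_l(x)\le3r$. So by \eqref{move},
\[
|T_r\nu_l(x)|+M_r\nu_l(x)\lesssim|T_{3r}\nu_l(z)|+M_{3r}\nu_l(z)\le S_l(z)\le1 .
\]
Hence $|D_l|\lesssim\min\{1,S_l\}$ on all of $\R^n$. By \eqref{Sl},
\[
\int|D_l|^2\,d\mu\lesssim\int_0^1t\,\mu(\{S_l>t\})\,dt\lesssim2^l\|\nu_l\| .\qedhere
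\]
\end{proof}

\subsection{The Analysis of the Linear Term}\label{s.linear}

We claim that
\begin{equation}\label{lin}
\Bigl|\int\phi_lD_l\,d\mu\Bigr|\lesssim2^l\|\nu_l\| .
\end{equation}

\begin{proof}
Since $\phi_{l_0+1}=0$, we may assume that $\rho_{l-1}$ is finite. We have $|\phi_l|\le2$, and
\[
|\phi_l(x)-\phi_l(y)|\le3\max_{j<l}|U_j(x)-U_j(y)| .
\]
To see this, suppose by symmetry that $U^*_{l-1}(x)\le U^*_{l-1}(y)$. If $U^*_{l-1}(x)\ge2$, both values of $\phi_l$ vanish. Otherwise $|U_{l-1}(x)|\le2$, and we use that $h$ is $1$-Lipschitz and bounded by $1$.

Now $\rho_j\ge\rho_{l-1}$ for $j<l$. So \eqref{holder} and \eqref{Mnu}, applied at the point $y$, give
\begin{equation}\label{phi}
|\phi_l(x)-\phi_l(y)|\lesssim\Bigl(\frac{|x-y|}{\rho_{l-1}(y)}\Bigr)^\delta,\qquad|x-y|\le2\rho_{l-1}(y).
\end{equation}
Fix $y$, and write $r=\rho_l(y)$ and $R=\rho_{l-1}(y)$, so that $R\ge r\ge\Phi_l(y)$. The kernel $(K_r-K_R)(x,y)$ is supported in $r\le|x-y|\le2R$. Freezing $\phi_l$ at $y$ and using \eqref{phi}, we obtain
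\begin{align*}
\Bigl|\int(K_r-K_R)(x,y)\phi_l(x)\,d\mu(x)\Bigr|
&\lesssim|T^*_r\mu(y)|+|T^*_R\mu(y)|\\
&\qquad+\int_{r\le|x-y|\le2R}\frac{|x-y|^{\delta-\alpha}}{R^\delta}\,d\mu(x)\\
&\lesssim|T^*_r\mu(y)|+|T^*_R\mu(y)|+M_r\mu(y).
\end{align*}
By \eqref{levelbound} this is $O(2^l)$. Integrate against $|\nu_l|$, using \eqref{Dl} and Fubini's theorem.
\end{proof}

By \eqref{split}, \eqref{quad}, \eqref{lin} and \eqref{geom}, we have $\mu(\{U^*_L\ge2\})\lesssim\mathcal I$. Together with \eqref{bad} and \eqref{reduce}, this proves \eqref{goal}, and so Proposition \ref{p.key}.

\subsection{The good-$\lambda$ inequality}

Assume \eqref{weaktest} and put $\gamma=(1-\beta)/2$, so that $(1+\gamma)\beta<1$. Fix $f$ with $\mathcal I=\int|f|v\,d\sigma<\infty$. Let $\nu=f\sigma$ and $\Omega_\lambda=\{T_\flat\nu>\lambda\}$.

Let $Q$ be a Whitney cube of $\Omega_\lambda$. By Lemma \ref{l.max} with $\rho=0$, there is $c>0$ such that
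\[
Q\cap\Omega_{(1+\gamma)\lambda}\cap\{M\nu\le c\gamma\lambda\}\subset\{T_\flat(\chi_{3Q}\nu)>\gamma\lambda/2\}.
\]
Apply Proposition \ref{p.key} with the measure $\mu=\chi_Q\omega$, the weight $(\fA+\tau)v$, and the set $E=\{x\in Q:\W(\chi_Q\omega)(x)\le\tau\}$. Since $\omega(Q\setminus E)\le\beta\omega(Q)$, the set on the left above has $\omega$-measure at most
\[
\beta\,\omega(Q)+\frac{C(\fA+\tau)}{\gamma\lambda}\int_{3Q}|f|\,v\,d\sigma .
\]
Sum over $Q$, and use \eqref{whitney} and Theorem \ref{t.FS}. This gives
\begin{equation}\label{goodlambda}
\omega(\Omega_{(1+\gamma)\lambda})\le\beta\,\omega(\Omega_\lambda)+\frac{C(\fA+\tau)}{\gamma\lambda}\,\mathcal I .
\end{equation}

For small $\lambda$, the set $\Omega_\lambda$ lies in a ball about the origin of radius $O(\lambda^{-1/\alpha})$. Since $\omega(B(0,R))=O(R^\alpha)$, the quantity $\Theta=\sup_{0<\lambda<\lambda_0}\lambda\,\omega(\Omega_\lambda)$ is finite for each $\lambda_0$. By \eqref{goodlambda},
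\[
\Theta\le(1+\gamma)\beta\,\Theta+C\gamma^{-1}(\fA+\tau)\,\mathcal I .
\]
Absorbing the first term and letting $\lambda_0\to\infty$ proves \eqref{suff}.

\section{The proof of Theorem \ref{t.main}: Necessity}

We prove that (1) implies (4), with $\tau\lesssim\fA+\fN$ and $C\lesssim1$. This gives $\fT\lesssim\fA+\fN$ and completes the proof of the theorem.

Rescale $v$ so that $\fA+\fN=1$. Let $A$ be a bounded Borel set and put $\mu=\chi_A\omega$. Then \eqref{weak} and \eqref{growth} hold for $\mu$, with $\fN$ and $\fA$ replaced by $1$. Fix $\lambda>0$, let $Z=\{x\in A:\W\mu(x)>\lambda\}$, and assume $\mu(Z)>0$.

\subsection{The test function}

Each $x\in Z$ has a radius $r$ with $|T^*_r\mu(x)|>\lambda\vv(x,r)$. Apply the Besicovitch covering theorem \cite[Theorem 2.7]{Ma} to the closed balls of radius $4r$ about these points. We obtain finitely many \emph{disjoint} closed balls $B_i=\overline B(x_i,4r_i)$ such that
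\[
|T^*_{r_i}\mu(x_i)|>\lambda v_i,\qquad m:=\sum_i\mu(B_i)\gtrsim\mu(Z),
\]
where $v_i=\vv(x_i,r_i)\in(0,\infty)$.

Choose Borel sets $Y_i\subset B(x_i,r_i)$ with $\sigma(Y_i)>0$ and $v\le2v_i$ on $Y_i$. Choose $|\theta_i|=1$ with $\theta_iT^*_{r_i}\mu(x_i)>0$. Define
\[
f_i=\theta_i\,\frac{\mu(B_i)}{v_i}\,\frac{\chi_{Y_i}}{\sigma(Y_i)},\qquad f=\sum_if_i,\qquad\nu=f\sigma,\qquad\rho=\sum_ir_i\chi_{Y_i}.
\]
Then $\int|f_i|v\,d\sigma\le2\mu(B_i)$.

By \eqref{move} and \eqref{growth}, $|T^*_{r_i}\mu(y)-T^*_{r_i}\mu(x_i)|\lesssim v_i$ for $y\in Y_i$. Also $|\sum_iT_{r_i}(f_i\sigma)|\le T^\rho_\flat\nu$. Fubini's theorem therefore gives
\begin{equation}\label{lower}
(\lambda-C)\,m\le\operatorname{Re}\sum_i\int f_i\,T^*_{r_i}\mu\,d\sigma\le\int T^\rho_\flat\nu\,d\mu .
\end{equation}
We must bound the last integral, although only a weak type inequality is available. The maximum principle supplies the missing integrability.

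\subsection{Two Easy Estimates}

First,
\begin{equation}\label{Mrho}
M^\rho\nu\lesssim1 .
\end{equation}
Indeed, suppose that $Y_i$ meets $B(x,s)$ and $r_i<s$. Then $B_i\subset B(x,6s)$, and so $v_i\ge\vv(x,6s)$. The measures $f_i\sigma$ with these indices thus have total mass at most $\mu(B(x,6s))/\vv(x,6s)$. This is $O(s^\alpha)$ by \eqref{growth}.

Second, for every Borel set $Y$ and every $t>0$,
\begin{equation}\label{weakrho}
\mu\bigl(\{T^\rho_\flat(\chi_Y\nu)>t\}\bigr)\le\frac6t\int_Y|f|\,v\,d\sigma .
\end{equation}
Indeed, if $y\in Y_i$ and $x\notin B_i$, then $K_{\max(r,r_i)}(x,y)=K_r(x,y)$ for all $r$. Hence
\[
T^\rho_\flat(\chi_Y\nu)\le T_\flat(\chi_Y\nu)+2\sum_i\chi_{B_i}T_\flat(\chi_Yf_i\sigma).
\]
The balls $B_i$ are disjoint, so \eqref{weakrho} follows by applying \eqref{weak} to each term.

\subsection{Exponential decay}

For $t>0$ let $\Omega_t=\{T^\rho_\flat\nu>t\}$, and let $Q$ be a Whitney cube of $\Omega_t$. If $Y_i$ meets $\widehat Q$, then $r_i\le\ell(Q)$ and $B_i\subset15Q$. Therefore
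\[
\int_{\widehat Q}|f|\,v\,d\sigma\le2\mu(15Q).
\]
By Lemma \ref{l.max}, \eqref{Mrho} and \eqref{weakrho}, for every $s>0$,
\[
\mu(Q\cap\Omega_{t+C+s})\le\mu\bigl(\{T^\rho_\flat(\chi_{\widehat Q}\nu)>s\}\bigr)\le\frac{12}s\,\mu(15Q).
\]
Sum over $Q$ using \eqref{whitney}, and take $s$ to be a large constant. We obtain $1\le C_2\lesssim1$ such that
\[
\mu(\Omega_{t+C_2})\le\tfrac12\,\mu(\Omega_t),\qquad t>0 .
\]
Together with \eqref{weakrho} for $Y=\R^n$, and since $m\le\|\mu\|$, this gives
\[
\int T^\rho_\flat\nu\,d\mu\le2\int_0^{C_2}\mu(\Omega_t)\,dt\le2\int_0^{C_2}\min\Bigl\{\|\mu\|,\frac{12m}t\Bigr\}dt\lesssim m\log\frac{e\|\mu\|}m .
\]
Comparison with \eqref{lower} shows that $\lambda\lesssim\log(e\|\mu\|/m)$. Hence $\mu(Z)\lesssim m\lesssim e^{-c\lambda}\|\mu\|$, which is \eqref{exptest}.

\section{The proofs of Theorem \ref{t.T} and the corollaries}

\subsection{Removing the truncations}

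We prove part (1) of Theorem \ref{t.T}, and may assume $\fA<\infty$. In case (II), $|Tf|\le T_\flat f$ everywhere. In case (I), $|Tf|\le T_\flat f+C|f|\lesssim T_\flat f+Mf$ almost everywhere \cite[Chapter I]{St}. So $\fN_0\lesssim\fA+\fN$ by Theorem \ref{t.FS}.

For the converse we adapt the Cotlar inequality of Nazarov, Treil and Volberg \cite{NTV1}. Rescale so that $\fA+\fN_0=1$, and fix $f$ with $\int|f|v\,dx<\infty$ and $\lambda>0$. Consider the points $x$ in the support of $\omega$ such that, for every ball $B$ centered at $x$,
\begin{equation}\label{cot}
\int_B|f|\,v\,dy\le\lambda\,\omega(B),\qquad\omega\bigl(B\cap\{|Tf|>\lambda\}\bigr)\le\tfrac14\,\omega(B).
\end{equation}
By the Besicovitch theorem and the weak type bound for $T$, the remaining points have $\omega$-measure $O(\lambda^{-1}\int|f|v\,dx)$. So it suffices to show that \eqref{cot} implies $T_\flat f(x)\lesssim\lambda$.

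The first inequality in \eqref{cot} gives
\begin{equation}\label{cot2}
\int_{B(x,s)}|f|\,dy\le\lambda\,\frac{\omega(B(x,s))}{\vv(x,s)},\qquad s>0 .
\end{equation}
Thus $Mf(x)\lesssim\lambda$ by \eqref{growth}.

Fix $r>0$ and put $B_k=B(x,2^kr)$. Let $N\ge0$ be the least integer with $\omega(B_{N+1})\le2^{\alpha+1}\omega(B_N)$. It exists because $\omega(B_0)>0$ and $\omega(B_k)=O(2^{k\alpha})$. Put $R=2^Nr$. For $k\le N$ we have $\omega(B_k)\le2^{-(\alpha+1)(N-k)}\omega(B_N)$ and $\vv(x,2^kr)\ge\vv(x,R)$. So \eqref{cot2} and \eqref{growth} give
\[
(2^kr)^{-\alpha}\int_{B_k}|f|\,dy\lesssim2^{-(N-k)}\lambda .
\]
Summing in $k$, and using $Mf(x)\lesssim\lambda$ for the last annulus, we get $|T_rf(x)-T_Rf(x)|\lesssim\lambda$.

By \eqref{kernel} and \eqref{move}, for $\omega$-a.e.\ $z\in B_N$,
\[
|T_Rf(x)|\le|Tf(z)|+|T(\chi_{B_{N+1}}f)(z)|+CMf(x).
\]
By \eqref{cot}, the first term on the right exceeds $\lambda$ on at most a quarter of $B_N$, as measured by $\omega$. The second exceeds $2^{\alpha+3}\lambda$ on a set of $\omega$-measure at most
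\[
\frac1{2^{\alpha+3}\lambda}\int_{B_{N+1}}|f|\,v\,dy\le\frac{\omega(B_{N+1})}{2^{\alpha+3}}\le\frac{\omega(B_N)}4 .
\]
Choosing $z$ outside these two sets gives $|T_Rf(x)|\lesssim\lambda$. This proves part (1).

\subsection{Necessity of the $A_1$ condition}

We prove part (2) of Theorem \ref{t.T} by the usual argument with approximate point masses. Constants may now depend on $J$ and on the ellipticity constant $c$.

For $\sigma$-a.e.\ $y$, inequality \eqref{env} holds and $\omega(\{y\})=0$. Fix such a point with $v(y)<\infty$. Given $\varepsilon>0$, choose $Y\subset B(y,\varepsilon)$ with $\sigma(Y)>0$ and $v\le v(y)+\varepsilon$ on $Y$. Let $f=\chi_Y/\sigma(Y)$.

If $C$ is large and $C\varepsilon\le|x-y|<s$, then \eqref{kernel} and ellipticity give
\[
\sum_j\Bigl|\int K^j(x,y')f(y')\,d\sigma(y')\Bigr|\ge\frac c2\,s^{-\alpha}.
\]
The $j$th term is at most $T^j_\flat(f\sigma)(x)$. In the Lebesgue setting it equals $|T^jf(x)|$ for $\omega$-a.e.\ such $x$. Therefore
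\[
\omega\bigl(B(y,s)\setminus B(y,C\varepsilon)\bigr)\lesssim s^\alpha(v(y)+\varepsilon)\sum_j\fN(K^j),
\]
and likewise with $\fN_0$. Letting $\varepsilon\to0$ gives \eqref{A1} with the stated constant.

\subsection{Proof of Corollary \ref{c.all}}

Let $v=M\omega+T^*_\natural\omega$. Fix $R>0$, and put $\mu=\chi_{B(0,4R)}\omega$ and $E=B(0,R)$. We claim that $|T^*_r\mu(x)|\lesssim v(y)$ whenever $x\in E$ and $y\in B(x,r)$.

If $r\ge R$, then $|T^*_r\mu(x)|\lesssim r^{-\alpha}\omega(B(y,6r))\lesssim M\omega(y)$.

If $r<R$, then $|T^*_r\mu(x)-T^*_r\mu(y)|\lesssim M\omega(y)$ by \eqref{move}. As a function of $z$, the difference
\[
\chi_{B(0,4R)}(z)K_r(z,y)-(K_r-K_R)(z,y)
\]
is supported in $R\le|z-y|\le6R$ and is $O(R^{-\alpha})$. Hence $|T^*_r\mu(y)|\le T^*_\natural\omega(y)+CM\omega(y)$, and the claim follows.

Proposition \ref{p.key} now applies with the weight $Cv$, and we let $R\to\infty$. The statement for $T$ follows from part (1) of Theorem \ref{t.T}.

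\subsection{Proof of Corollary \ref{c.MW}}

Here $v=Mu$ and $\fA\le1$. By Theorems \ref{t.main} and \ref{t.T}, it is enough to check that $\vv(x,r)\approx M_ru(x)$. One inequality is \eqref{growth}.

For the other, $M(\chi_{B(x,2r)^c}u)\lesssim M_ru(x)$ on all of $B(x,r)$. By the unweighted weak type inequality, $M(\chi_{B(x,2r)}u)\lesssim M_ru(x)$ on at least half of $B(x,r)$. Hence $\vv(x,r)\lesssim M_ru(x)$.

\end{document}
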